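\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\thesection}{\Roman{section}}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Co}{Corollary}[section]
\newtheorem{Lm}{Lemma}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Dfi}{Definition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\ww}{\mathbf{w}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Br}{Br}

\begin{document}
\title{The Regularity of Target Stationary Maps in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract: }{\it Let $\Phi$ be a nonconstant $W^{1,n}$ map of bounded distortion from a closed connected manifold of dimension $n\ge3$ into a closed submanifold of $\R^m$, carrying a bounded real multiplicity $N\ge1$. Suppose that the image of almost every subdomain is a stationary varifold away from the image of its boundary. We prove that $N$ is constant, that $\Phi$ has discrete fibres, and that $\Phi$ parametrizes a smooth minimal submanifold outside a closed null set which disconnects no domain. A local version shows that a stationary varifold of density at least one supported by a connected Lipschitz submanifold has constant density and a singular set of codimension at least three.}

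\medskip

\noindent{\bf Math. Class. 49Q20, 49Q05, 30C65, 53A10, 58E20}

\section{Introduction}

In \cite{Ri2} Rivi\`ere studied the weakly conformal maps of a surface whose restriction to almost every subdomain is stationary under deformations of the target, and he showed that they are smooth and harmonic. His idea was to localize in the domain, so that the monotonicity formula and Allard's theorem see one sheet of the image at a time, and then to recover the test functions of the domain through an integration by parts formula. The maps produced by the min-max method of \cite{Ri1} carry in addition an integer multiplicity. Pigati and Rivi\`ere \cite{PR} proved that this multiplicity is constant. They regard their result as a constancy theorem, and they point to the difficulty of obtaining such theorems in other settings; the case of varifolds supported in a Lipschitz graph is due to Duggan \cite{Du}. The proof in \cite{PR} is two-dimensional: it uses holomorphic functions, quasiconformal changes of coordinates in the plane, and a version of Moore's theorem on triods.

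We solve here the regularity and constancy problem in every dimension $n\ge3$ and every codimension. The multiplicity may take real values. Since conformal coordinates no longer exist in general, we replace conformality by bounded distortion.

Throughout, $(\Sigma,h)$ is a smooth connected Riemannian manifold without boundary, of dimension $n\ge3$, and $M$ is a smooth closed submanifold of $\R^m$, or $\R^m$ itself. A map $\Phi\in W^{1,n}_{loc}(\Sigma,M)$ has {\it bounded distortion} if, for some constant $K$,
\begin{equation}\label{dist}
|d\Phi|^n\le K\,J\quad\text{a.e.},\qquad J:=\sqrt{\det(d\Phi^t\,d\Phi)},
\end{equation}
where $|\cdot|$ is the operator norm. Weakly conformal maps are those for which $K=1$. Where $J(x)>0$ we denote by $T=T_x$ the image of $d\Phi(x)$, and by $H(x)$ the trace on $T_x$ of the second fundamental form $\mathbb I$ of $M$. Thus $H\perp T$, and $|H|\le\Lambda$ for a constant $\Lambda=\Lambda(M)$. A {\it multiplicity} is a function $N\in L^\infty_{loc}(\Sigma)$ with $N\ge1$. We put $\mu:=NJ\,dvol_h$. For $U\Subset\Sigma$, the image of $\mu|_U$ under $x\mapsto(\Phi(x),T_x)$ is a varifold $\vv_U$. By the area formula it is rectifiable, and its multiplicity is the sum of $N$ over the preimages.

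\begin{Dfi}
A property holds for {\bf almost every domain} if, for each nonnegative $\rho\in C^\infty_c(\Sigma)$, it holds for $U=\{\rho>t\}$ for almost every $t>0$.
\end{Dfi}

For almost every domain $U$ the trace of $\Phi$ belongs to $W^{1,n}(\p U)$. It is then continuous, and $\Phi(\p U)$ is compact.

\begin{Dfi}
The pair $(\Phi,N)$ is {\bf target stationary} if for almost every domain $U$
\begin{equation}\label{stat}
\int_U\big[(\dv_TF)(\Phi)+H\cdot F(\Phi)\big]\,d\mu=0\qquad\forall F\in C^\infty_c(\R^m\setminus\Phi(\p U),\R^m),
\end{equation}
and if for every compact set $Q\subset\Sigma$
\begin{equation}\label{growth}
\sup_{p\in\R^m,\ t>0}\ t^{-n}\,\mu\big(Q\cap\Phi^{-1}(B^m_t(p))\big)<\infty .
\end{equation}
\end{Dfi}

Condition (\ref{stat}) says that $\vv_U$ is stationary in $M\setminus\Phi(\p U)$. When $\Sigma$ is closed, (\ref{growth}) follows from (\ref{stat}) by the monotonicity formula for $\vv_\Sigma$. It is included only to allow local statements.

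We call $x\in\Sigma$ {\it regular} if $\Phi$ maps a neighbourhood of $x$ homeomorphically onto a smooth embedded minimal $n$-dimensional submanifold of $M$. The regular points form an open set $\cG$, and we put $\cB:=\Sigma\setminus\cG$. For a function $\varphi$ on $\Sigma$ we define $\nabla^\Phi\varphi\in T$, $\mu$-almost everywhere, by $d\varphi=\nabla^\Phi\varphi\cdot d\Phi$.

\begin{Th}\label{th1}
Let $\Phi$ be nonconstant and of bounded distortion, and let $(\Phi,N)$ be target stationary. Then:
\begin{itemize}
\item[(i)] $\Phi$ is locally H\"older continuous, its fibres are discrete, and $J>0$ almost everywhere.
\item[(ii)] $N$ is almost everywhere equal to a constant.
\item[(iii)] Compact subsets of $\cB$ have Hausdorff dimension less than $n$, and $\mathcal H^n(\Phi(\cB))=0$. For every connected open set $O\subset\Sigma$, the set $O\setminus\cB$ is connected.
\item[(iv)] $\Phi$ solves the minimal surface system weakly on all of $\Sigma$:
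\begin{equation}\label{EL}
\int_\Sigma\big[\nabla^\Phi\varphi+\varphi\,H\big]\,d\mu=0\qquad\forall\varphi\in C^\infty_c(\Sigma).
\end{equation}
\end{itemize}
\end{Th}

Conversely, (\ref{EL}) implies both (\ref{stat}) and (\ref{growth}); see proposition~\ref{propA}. In particular, by the Piola identity, quasiregular maps into $\R^n$ are target stationary with $N=1$. Theorem~\ref{th1} is thus a counterpart, for minimal submanifolds, of the theorems of Reshetnyak and of \v Cernavski\u{\i} and V\"ais\"al\"a (see \cite{Ric}). These examples also show that (iii) is optimal. The set $\cB$ of the winding map is an $(n-2)$-plane, and a quasiconformal change of variables can bring its Hausdorff dimension arbitrarily close to $n$ \cite{GV}.

The next result says that, up to codimension three, all singular points are branch points. By a tangent cone at $x$ we mean a tangent cone of $\vv_U$ at $\Phi(x)$, where $U$ is a small neighbourhood of $x$.

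\begin{Th}\label{th2}
In theorem~\ref{th1} normalize $N=1$, and let $\cB'$ be the set of points of $\cB$ at which some tangent cone is a multiple of a plane. Then $\Phi(\cB\setminus\cB')$ has Hausdorff dimension at most $n-3$. At each point of $\cB'$, a sequence of rescalings of $\Phi$ converges to a quasiregular map from $\R^n$ into such a plane. Its local degree at the origin is $\pm q$, where $q\ge2$ is the multiplicity of the plane.
\end{Th}

We draw two consequences. The first concerns varifolds given without a parametrization. A {\it Lipschitz $n$-submanifold} is a set in which each point has an open neighbourhood bi-Lipschitz homeomorphic to a ball of $\R^n$. It need not be locally a graph.

\begin{Co}\label{co1}
Let $\vv$ be a stationary $n$-varifold in an open subset of $M$, with density at least $1$ almost everywhere. Assume that its support is a connected Lipschitz $n$-submanifold. Then the density is almost everywhere constant, and the support is smooth outside a closed set of Hausdorff dimension at most $n-3$.
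\end{Co}

This bound is attained by $C\times\R^{n-3}$, where $C$ is the cone over the minimal embedding $S^2\to S^6$ given by the spherical harmonics of degree three. The second consequence carries the theorems of \cite{Ri2} and \cite{PR} to all dimensions.

\begin{Co}\label{co2}
If $\Phi$ is nonconstant and weakly conformal and $(\Phi,N)$ is target stationary, then $N$ is constant and $\Phi$ is an $n$-harmonic map, locally of class $C^{1,\alpha}$. It is a smooth minimal immersion outside a discrete set.
\end{Co}

The last sentence of corollary~\ref{co2} uses a recent theorem of Iliashenko \cite{Il}; see also Ikonen \cite{Ik} for calibrated maps. These two works start from conformal maps without multiplicity which already satisfy an equation in the domain. For general stationary {\it integral} varifolds, the recent preprints \cite{OA1,OA2} show that the singular set is null and has dimension at most $n-1$. They do not cover real multiplicities, and a singular set of that size may separate sheets of different multiplicities, as a union of half-planes shows. We do not use them. We make no estimate of the dimension of the set of those branch points at which the image itself is singular.

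The proof keeps the localization of \cite{Ri2} and, as in \cite{PR}, rescales the domain together with the target. It has two main new steps. A degree argument shows that when the rescaled maps have a flat limit, the multiplicity of this limit cannot be created by a superposition of lighter sheets (lemma~\ref{flat}). A Baire argument, combined with a choice of balls of which the lighter sheets fill exactly one half, then produces such a flat limit wherever the theorem could fail (lemma~\ref{sep}).

\section{The partial regularity.}

We write $\omega_n$ for the volume of the unit ball of $\R^n$, and $\Theta(\vv,p)$ for the density of an $n$-varifold $\vv$ at $p$. We use the following classical facts \cite{Al1,Si,Wh}.
\begin{itemize}
\item[(V1)] If $\vv$ has mean curvature bounded by $\Lambda$ in $B^m_R(p)$, then $e^{\Lambda t}\|\vv\|(B^m_t(p))/\omega_nt^n$ is nondecreasing on $(0,R)$. Among such varifolds, $\Theta(\vv,p)$ is jointly upper semicontinuous in $(\vv,p)$.
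\item[(V2)] A varifold with bounded mean curvature and positive density almost everywhere is rectifiable. A stationary varifold supported in a connected smooth $n$-submanifold is a constant multiple of it.
\item[(V3)] Let $\vv$ be stationary and rectifiable in $\R^m$, with $\|\vv\|(B_t^m(p))\le\theta_0\omega_nt^n$ for all $p,t$. If $Z=\{\Theta(\vv,\cdot)=\theta_0\}$ is not empty, it is an affine subspace, and $\vv$ is invariant under dilations centred on $Z$ and translations along $Z$.
\item[(V4)] There is $\ep_0=\ep_0(n,m)\in(0,1)$ with the following property. Suppose that near $p\in\spt\|\vv\|$ the varifold $\vv$ is rectifiable, with bounded mean curvature and multiplicity at least $d>0$. If $\Theta(\vv,p)<(1+\ep_0)d$, then $\spt\|\vv\|$ is a $C^{1,3/4}$ submanifold near $p$.
\end{itemize}
We also use the Sobolev inequality on spheres: for $f\in W^{1,n}(B_b(x),\R^l)$,
\begin{equation}\label{sob}
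\int_a^b\big(\diam f(\p B_\rho(x))\big)^n\,\frac{d\rho}{\rho}\le C\int_{B_b(x)}|df|^n .
\end{equation}
From now on $(\Phi,N)$ satisfies the hypotheses of theorem~\ref{th1}. The first lemma follows \cite[Section 2]{PR}. Its proof does not use (\ref{growth}).

\begin{Lm}\label{cont}
The map $\Phi$ has a continuous representative. For every open $U\Subset\Sigma$ with $U\ne\Sigma$, identity (\ref{stat}) holds, and
\begin{equation}\label{low}
\Theta(\vv_U,p)\ge1\qquad\forall p\in\Phi(U)\setminus\Phi(\p U).
\end{equation}
If moreover $\Lambda\diam\Phi(U)\le1$, then
\begin{equation}\label{maxp}
\diam\Phi(U)=\diam\Phi(\p U).
\end{equation}
\end{Lm}

\noindent{\bf Proof of lemma~\ref{cont}.} In a chart, let $\mathcal E:=\int_{B_{2r}(x)}|d\Phi|^n$. By (\ref{sob}) there is $\rho\in(r,2r)$ such that (\ref{stat}) holds on $U=B_\rho(x)$ and $\Gamma:=\Phi(\p U)$ has diameter at most $C\mathcal E^{1/n}$. Consider
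\[
f:=\dist\big(\Phi,\ \Gamma\cup\spt\|\vv_U\|\big).
\]
It vanishes $\mu$-a.e.\ in $U$, hence by (\ref{dist}) a.e.\ on $U\cap\{d\Phi\ne0\}$. So $df=0$ a.e.\ in $U$. As its trace is zero, $f=0$.

The multiplicity of $\vv_U$ is at least $1$. By (V1), its density is at least $1$ at every $p\in\spt\|\vv_U\|\setminus\Gamma$, and $\min\{1,\dist(p,\Gamma)\}^n\le C\mu(U)\le C\mathcal E$. For small $r$, the essential oscillation of $\Phi$ on $B_r(x)$ is therefore at most $C\mathcal E^{1/n}$. This gives the continuity.

Now let $U$ be as in the statement and let $F$ be supported away from $\Phi(\p U)$. Choose a nonnegative $\rho\in C_c^\infty(U)$ equal to $1$ on the compact set $U\cap\Phi^{-1}(\spt F)$. Identity (\ref{stat}) on $\{\rho>t\}$, for a suitable $t\in(0,1)$, is the same as (\ref{stat}) on $U$. The function $f$ associated with $U$ is locally constant in $U$ and vanishes on $\p U$. Hence it vanishes in $U$, and (\ref{low}) follows.

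Finally let $p\in\Phi(\overline U)$ and $R>\max_{\p U}|\Phi-p|$. Take $F(q)=\gamma(|q-p|)(q-p)$, cut off far from $\Phi(\overline U)$, with $\gamma$ smooth, nondecreasing and vanishing exactly on $[0,R]$. The integrand in (\ref{stat}) is at least $(n-1)\gamma(|\Phi-p|)$. Thus $\vv_U$ is supported in $\overline B{}^m_R(p)$, and by (\ref{low}) so is $\Phi(U)$. We have shown that $|\Phi-p|$ attains its maximum over $\overline U$ on $\p U$. Applying this twice gives (\ref{maxp}).\hfill$\Box$

\medskip

Around any point of $\Sigma$ we can now choose a coordinate ball $\Omega\subset\R^n$ such that $\Lambda\diam\Phi(\Omega)\le1$, such that (\ref{dist}) holds for the Euclidean metric with a new constant $K$, and such that
\begin{equation}\label{en}
\int_{\Omega\cap\Phi^{-1}(B^m_t(p))}|d\Phi|^n\le K\mu\big(\Omega\cap\Phi^{-1}(B^m_t(p))\big)\le C_0\,t^n\qquad\forall p,t.
\end{equation}
The measure $\mu$ does not depend on the metric of the domain. All local arguments below take place in such a ball. We put
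\[
L(x,r):=\max_{\overline B_r(x)}|\Phi-\Phi(x)|.
\]
The following estimates are modelled on the capacity estimates for quasiregular maps \cite{Ric}.

\begin{Lm}\label{disc}
There are constants $\kappa>1$ and $C_1$ such that, whenever $B_{2\kappa r}(x)\Subset\Omega$,
\begin{gather}
\min_{\p B_\rho(x)}|\Phi-\Phi(x)|\ge2L(x,r)>0\quad\text{for some }\rho\in[r,\kappa r],\label{round}\\
L(x,2r)\le C_1L(x,r).\label{doub}
\end{gather}
The map $\Phi$ is locally H\"older continuous and has discrete fibres, and $\mu$ is positive on nonempty open sets.
\end{Lm}

\noindent{\bf Proof of lemma~\ref{disc}.} Let $p=\Phi(x)$, and assume first that $L:=L(x,r)>0$. Fix a cut-off function $\chi$ equal to $1$ on $[0,3]$ and to $0$ on $[4,\infty)$, and set
\[
G(q):=\Big(\chi\big(|q-p|/L\big)(q-p),\ \min\{|q-p|,4L\}\Big)\in\R^{m+1}.
\]
This map has a universal Lipschitz constant and is constant outside $B^m_{4L}(p)$. By (\ref{en}), $\int_\Omega|d(G\circ\Phi)|^n\le CC_0L^n$. If $\kappa$ is large in terms of $n,m,C_0$, then (\ref{sob}) gives $\rho\in[r,\kappa r]$ with $\diam G(\Phi(\p B_\rho(x)))<L$. Suppose that $|\Phi-p|<2L$ at some point of $\p B_\rho(x)$. Then $|\Phi-p|<3L$ on the whole sphere, and so $\diam\Phi(\p B_\rho(x))<L$. This contradicts (\ref{maxp}). Hence (\ref{round}) holds when $L>0$.

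Suppose that $\Phi$ equals a constant $p$ on some open set. Let $O$ be a component of the interior of $\Phi^{-1}(p)$. Since $\Phi$ is not constant, there is $y\in\p O$, and $L(y,r)>0$ for all small $r$. By the previous step, arbitrarily small spheres centred at $y$ miss $\Phi^{-1}(p)$. This is impossible, because $O$ is connected and $y\in\overline O$. Thus $L$ never vanishes.

Let $s=L(x,r)$, $t=L(x,2r)$ and
\[
f:=\log\Big(s^{-1}\min\big\{t,\max\{s,|\Phi-\Phi(x)|\}\big\}\Big).
\]
This function vanishes on $B_r(x)$. By (\ref{round}) it equals $\log(t/s)$ on a sphere $\p B_\rho(x)$ with $\rho\le2\kappa r$. H\"older's inequality along the radii bounds its energy from below, and (\ref{en}), applied to dyadic balls, bounds it from above:
\[
n\omega_n(\log2\kappa)^{1-n}\log^n(t/s)\le\int_\Omega|df|^n\le CC_0\big(1+\log(t/s)\big).
\]
This proves (\ref{doub}).

By (\ref{round}), $L(x,r)\le\frac12L(x,\kappa r)$, which gives the H\"older continuity. By (\ref{round}) and (\ref{low}), every $x$ is the centre of arbitrarily small balls $U$ with $\Theta(\vv_U,\Phi(x))\ge1$. In particular $\mu(U)>0$. Taking disjoint such balls around distinct points of a fibre, we see from (\ref{en}) that a fibre has at most $C_0/\omega_n$ points in $\Omega$.\hfill$\Box$

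\medskip

Following \cite{PR}, we define the {\it local density} by
\[
\theta(x):=\Theta(\vv_U,\Phi(x)),
\]
where $U$ is any neighbourhood of $x$ whose closure is compact and meets the fibre of $x$ only at $x$. The choice of $U$ is irrelevant. We have $\theta\ge1$ and, for every open $U\Subset\Sigma$,
\begin{equation}\label{sum}
\Theta(\vv_U,p)=\sum_{x\in U\cap\Phi^{-1}(p)}\theta(x)\qquad\forall p\notin\Phi(\p U).
\end{equation}
By (V1) and (\ref{sum}), $\theta$ is upper semicontinuous.

\begin{Lm}\label{allard}
If $N\ge d$ holds $\mu$-a.e.\ near $x$ and $\theta(x)<(1+\ep_0)d$, then $x\in\cG$ and $N$ is $\mu$-a.e.\ constant near $x$.
\end{Lm}

\noindent{\bf Proof of lemma~\ref{allard}.} Let $U$ be a small neighbourhood of $x$. By (V4), near $\Phi(x)$ the varifold $\vv_U$ is the graph $S$ of a $C^{1,3/4}$ map $u$ over a ball of $\R^n$, with a bounded multiplicity $\vartheta$. We first check that $\vartheta$ is constant.

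Let $u_\ep$ be a mollification of $u$, let $X_\ep(\xi)=(\xi,u_\ep(\xi))$, and let $a_\ep$ be the area element of $X_\ep$. For a test vector field $\zeta$ on the ball, put
\[
F_\ep(\xi,\eta):=a_\ep(\xi)^{-1}\,dX_\ep(\xi)\,\zeta(\xi),
\]
cut off in $\eta$ away from $S$. The divergence of $F_\ep$ along the graph of $u_\ep$ is $a_\ep^{-1}\dv\zeta$. Its divergence along $S$ differs from this by at most $C|du-du_\ep|\,|dF_\ep|\le C\ep^{3/4}\ep^{-1/4}$. Moreover $F_\ep$ converges uniformly on $S$ to a tangent field, and $H\perp T$. In the limit, (\ref{stat}) gives $\int\vartheta\,\dv\zeta\,d\xi=0$. So $\vartheta\equiv\theta(x)$. Then $S$ is a $C^{1,3/4}$ stationary submanifold of $M$, and it is smooth by elliptic regularity.

By (V1), $\theta\ge d$ everywhere in $U$. Since $\vartheta<2d$, formula (\ref{sum}) shows that, for a small ball $B$ centred at $\Phi(x)$, the proper map $\Phi:U\cap\Phi^{-1}(B)\to S\cap B$ is bijective. It is therefore a homeomorphism, and the area formula gives $N=\vartheta$ $\mu$-a.e.\ on its domain.\hfill$\Box$

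\section{The blow-up analysis.}

In this section and the next, $\dim$ denotes the topological dimension. We need the following facts.
\begin{itemize}
\item[(T1)] A continuous map between Euclidean spaces with finite fibres does not lower the dimension of $\sigma$-compact sets. A subset of $\R^l$ with empty interior has dimension at most $l-1$. A relatively closed set of dimension at most $n-2$ in a connected open subset of $\R^n$ has a dense connected complement \cite{HW}.
\item[(T2)] Let $\Psi:\R^n\to\R^n$ be continuous, open and discrete, and let $\Br\Psi$ be the closed set where it is not a local homeomorphism. Then $\dim\Br\Psi\le n-2$, and the local degrees of $\Psi$ are nonzero and all of the same sign \cite{Va}.
\item[(T3)] A nonconstant quasiregular map $\Psi$ has a positive Jacobian almost everywhere, and $\Psi(\Br\Psi)$ is Lebesgue null \cite{Ric}.
\end{itemize}

\subsection{The limiting maps.}

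Let $z_k\to x_0\in\Omega$ and $r_k\to0$. Put $t_k:=L(z_k,r_k)$, which tends to zero, and
\[
\Phi_k(y):=t_k^{-1}\big(\Phi(z_k+r_ky)-\Phi(z_k)\big),\qquad N_k(y):=N(z_k+r_ky).
\]
We denote by $J_k$, $T_k$, $\mu_k$, $\vv_{k,U}$, $\theta_k$ the objects associated with $(\Phi_k,N_k)$. The mean curvature is now bounded by $t_k\Lambda$.

By (\ref{doub}) the maps $\Phi_k$ are locally bounded, and by (\ref{round}) they are locally equicontinuous. By (\ref{en}), $\mu_k$ and $|d\Phi_k|^n\,dy$ have locally bounded mass. Let $\mathrm{Gr}$ be the Grassmannian of $n$-planes of $\R^m$. Along a subsequence, $\Phi_k$ converges locally uniformly to a map $\Psi\in W^{1,n}_{loc}(\R^n,\R^m)$, and the measures $(\mathrm{id},T_k)_*\mu_k$ converge to a Radon measure $V$ on $\R^n\times\mathrm{Gr}$. We call $\Psi$ a {\it blow-up at $x_0$}.

Let $\mu_\infty=\lim\mu_k$. For a bounded open set $U$, let $\ww_U$ be the image of $V|_{U\times\mathrm{Gr}}$ under $(y,T)\mapsto(\Psi(y),T)$. Let $\ww$ be the image of the whole of $V$.

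\begin{Lm}\label{blow}
Every blow-up at $x_0$ has the following properties.
\begin{itemize}
\item[(a)] $\ww_U$ is stationary in $\R^m\setminus\Psi(\p U)$. In this open set its support is $\Psi(U)\setminus\Psi(\p U)$, and its density on the support is at least $1$.
\item[(b)] $\ww$ is stationary in $\R^m$ and has density at least $1$ on its support, which contains $\Psi(\R^n)$. Moreover $\|\ww\|(B^m_t(p))\le\theta(x_0)\,\omega_nt^n$ for all $p,t$.
\item[(c)] The fibres of $\Psi$ have at most $\theta(x_0)$ points, and $\mu_\infty$ is positive on nonempty open sets. The local density $\theta_\infty$ defined by the varifolds $\ww_U$ satisfies (\ref{sum}), and $\theta_\infty(y)\ge\limsup\theta_k(y_k)$ whenever $y_k\to y$.
\item[(d)] $\Psi$ is differentiable almost everywhere and has bounded distortion.
\item[(e)] If $\Psi$ maps an open set $W$ into an $n$-plane $P$, then $\Psi:W\to P$ is open.
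\end{itemize}
\end{Lm}

\noindent{\bf Proof of lemma~\ref{blow}.} Let $\phi$ be continuous with compact support in $(\R^m\setminus\Psi(\p U))\times\mathrm{Gr}$. For large $k$ the functions $\phi(\Phi_k(y),T)$ on $U\times\mathrm{Gr}$ are supported in a fixed compact set, and they converge uniformly. Hence $\vv_{k,U}\to\ww_U$ in $\R^m\setminus\Psi(\p U)$. Now (a) follows from (\ref{low}) and (V1).

Inequalities (\ref{round}) and (\ref{doub}) pass to $\Psi$ at all points and scales. The strict inequality persists, because $\max_{\overline B_1}|\Psi|=1$, $\Psi(0)=0$, and (\ref{doub}) prevents $\Psi$ from being constant on a ball. In particular there are radii $\rho_j\to\infty$ with $\min_{\p B_{\rho_j}}|\Psi|\to\infty$.

Let $U_0$ be a small neighbourhood of $x_0$. By (V1),
\[
\limsup_{k\to\infty}\frac{\|\vv_{U_0}\|(B^m_{s_k}(p_k))}{\omega_ns_k^n}\le\theta(x_0)\qquad\text{whenever }p_k\to\Phi(x_0),\ s_k\to0.
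\]
This gives the mass bound in (b). The rest of (b) follows from (a) and (V1), since $\ww$ is the increasing limit of $\ww_{B_{\rho_j}}$. The first assertions of (c) are obtained as in lemma~\ref{disc}, and the last one follows from (V1) and (\ref{sum}).

Identity (\ref{maxp}) on balls also passes to $\Psi$. Together with (\ref{sob}) it gives
\begin{equation}\label{osc}
\big(\diam\Psi(B_r(y))\big)^n\le C\int_{B_{2r}(y)}|d\Psi|^n .
\end{equation}
By Stepanov's theorem, $\Psi$ is differentiable almost everywhere. At a point of differentiability, (\ref{round}) shows that the least singular value of $d\Psi$ is at least $2|d\Psi|/\kappa$. This is (d).

For (e), take a small ball $U\Subset W$ centred at $y$ with $\Psi(y)\notin\Psi(\p U)$. By (a) and (V2), $\ww_U$ is a positive multiple of $P$ near $\Psi(y)$. So $\Psi(U)$ contains a neighbourhood of $\Psi(y)$ in $P$.\hfill$\Box$

\subsection{The multiplicity of a flat limit.}

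We call a blow-up {\it flat} if it takes its values in an $n$-plane.

\begin{Lm}\label{flat}
Let $\Psi$ be a flat blow-up with values in $P$. Then $\Psi$ is quasiregular for a suitable orientation of $P$, and
\[
\dim\Br\Psi\le n-2,\qquad\mu_\infty(\Br\Psi)=0.
\]
Outside $\Br\Psi$ the function $\theta_\infty$ is equal to a constant $c$, and
\begin{equation}\label{strong}
\lim_{k\to\infty}\mu_k\big(B_1\cap\{N_k<\tau\}\big)=0\qquad\forall\tau<c.
\end{equation}
\end{Lm}

\noindent{\bf Proof of lemma~\ref{flat}.} By lemma~\ref{blow}, $\Psi$ is open and discrete. By (T2) its Jacobian has a constant sign, so $\Psi$ is quasiregular by lemma~\ref{blow}(d). By (V2), $\ww$ is a multiple of $P$. Hence $\mu_\infty(\Br\Psi)=0$ by (T3), and $V$ is concentrated on $\R^n\times\{P\}$. Again by (V2), $\theta_\infty$ is locally constant on the connected set $\R^n\setminus\Br\Psi$.

Since $\Br\Psi$ is closed and $\mu_\infty$-null, it suffices to prove (\ref{strong}) with $B_1$ replaced by a ball $B_a(y_*)$ such that $\Psi$ is injective on $\overline B_{3a}(y_*)$. We omit the centre $y_*$ from the notation. We identify planes with orthogonal projections and put
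\[
f_k:=P\circ\Phi_k,\qquad e_k:=|T_k-P|,\qquad\eta_k:=\int_{B_{3a}}e_k\,d\mu_k .
\]
Then $f_k\to\Psi$ locally uniformly and $\eta_k\to0$. Let $\delta_k:=\sqrt{\eta_k}+1/k$ and
\[
G_k:=\Big\{y\in B_a\ :\ \int_{B_r(y)}e_k\,d\mu_k\le\delta_k\,\mu_k(B_r(y))\quad\forall r\le a\Big\}.
\]
By the covering and differentiation theorems of Besicovitch, $\mu_k(B_a\setminus G_k)\le C\eta_k/\delta_k\to0$, and $e_k\le\delta_k$ holds $\mu_k$-a.e.\ on $G_k$.

\medskip

\noindent{\it Step 1. For large $k$ we have}
\begin{equation}\label{single}
\overline B_{3a}\cap f_k^{-1}(f_k(y))=\{y\}\qquad\forall y\in G_k.
\end{equation}
Otherwise, along a subsequence, there are $y_k\in G_k$ such that
\[
\rho_k:=\max\big\{|y-y_k|\ :\ y\in\overline B_{3a},\ f_k(y)=f_k(y_k)\big\}>0.
\]
Since $\Psi$ is injective on $\overline B_{3a}$, we have $\rho_k\to0$ and $\deg(f_k,B_{3a},f_k(y_k))=\pm1$ for large $k$. By excision,
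\begin{equation}\label{deg}
\deg\big(f_k,B_{R\rho_k}(y_k),f_k(y_k)\big)=\pm1\qquad\forall R\in(1,2).
\end{equation}
Let $\Phi_k'$ be the rescalings of $\Phi$ with centres $z_k+r_ky_k$ and radii $r_k\rho_k$, and let $\Psi'$ be a corresponding blow-up. We have $|(I-P)d\Phi_k|^n\le Ke_kJ_k$. Since $y_k\in G_k$, for each fixed $R$ and large $k$ this gives
\[
\int_{B_R(0)}|(I-P)\,d\Phi'_k|^n\le K\delta_k\,\mu_k'(B_R(0))\longrightarrow0.
\]
As $\Psi'(0)=0$, the map $\Psi'$ takes its values in $P$. It is therefore open and discrete, and it is the limit of $P\circ\Phi'_k$. By the definition of $\rho_k$ it vanishes at a point of the unit sphere, as well as at the origin. Choose $R\in(1,2)$ such that $\Psi'$ has no zero on $\p B_R(0)$. By (T2), $|\deg(\Psi',B_R(0),0)|\ge2$. This contradicts (\ref{deg}).

\medskip

\noindent{\it Step 2. The projected mass.} Let $\nu_k:=(f_k)_*(\mu_k|_{B_{3a}})$, and let $g_k$ be the density of its absolutely continuous part with respect to the Lebesgue measure $\mathcal L^n$ of $P$. On the open set $D:=\Psi(B_{2a})$ we have $\nu_k\rightharpoonup c\,\mathcal L^n$. We claim that $g_k\to c$ locally in measure in $D$. This is Allard's strong constancy lemma \cite{Al2}, and we recall the argument.

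For $\zeta\in C_c^\infty(D,P)$, use $F=\zeta\circ P$, cut off far away, in the first variation of $\vv_{k,B_{3a}}$. This is allowed for large $k$, independently of $\zeta$, and gives
\[
\Big|\int\dv\zeta\,d\nu_k\Big|\le C\eta_k\|d\zeta\|_\infty+Ct_k\|\zeta\|_\infty .
\]
Fix $\chi\in C_c^\infty(D)$ and let $\sigma_k:=\chi\,(\nu_k-c\,\mathcal L^n)$. It follows that $\nabla\sigma_k=\dv X_k+b_k$, where $X_k$ and $b_k$ are measures supported in $\spt\chi$, the mass of $X_k$ tends to zero, and $b_k$ has bounded mass and tends weakly to zero. If $\Gamma$ is the fundamental solution of the Laplacian, then
\[
\sigma_k=\nabla^2\Gamma*X_k+\nabla\Gamma*b_k .
\]
The last term tends to zero in $L^1_{loc}$, because convolution with $\nabla\Gamma$ is compact from such measures into $L^1_{loc}$. We mollify the identity, apply the Calder\'on--Zygmund weak $L^1$ estimate to the first term on the right, and let the mollification parameter tend to zero. Fatou's lemma shows that $\chi(g_k-c)-\nabla\Gamma*b_k$ tends to zero in weak $L^1$. This proves the claim.

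\medskip

\noindent{\it Step 3. Conclusion.} Fix $\tau<\tau'<c$. Choose a set $A_k\subset G_k\cap\{N_k<\tau\}$ of full $\mu_k$-measure, on which $e_k\le\delta_k$, and which is a countable union of compact sets where $\Phi_k$ is Lipschitz. For large $k$ we have $N_kJ_k\le\tau'|\det df_k|$ a.e.\ on $A_k$. By (\ref{single}) and the area formula,
\[
\nu_k(Y)=\mu_k\big(A_k\cap f_k^{-1}(Y)\big)\le\tau'\,\mathcal L^n(Y)\qquad\text{for every Borel set }Y\subset f_k(A_k).
\]
Thus $g_k\le\tau'$ a.e.\ on $f_k(A_k)$. These sets lie in a fixed compact subset of $D$, so step 2 gives $\mathcal L^n(f_k(A_k))\to0$. Taking $Y=f_k(A_k)$, we obtain $\mu_k(A_k)\to0$.\hfill$\Box$

\subsection{Limits with values in a union of half-planes.}

We say that $\Psi$ is {\it flat near $y$} if it maps a neighbourhood of $y$ into an $n$-plane. By lemma~\ref{blow}(e), this plane is unique and is a locally constant function of $y$.

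\begin{Lm}\label{book}
Let $\Psi$ be a blow-up and let $W\subset\R^n$ be open and connected. Assume that $\Psi(W)$ is contained in a finite union of closed $n$-dimensional half-planes with a common boundary $Z$. Then $\Psi(W)$ is contained in an $n$-plane.
\end{Lm}

\noindent{\bf Proof of lemma~\ref{book}.} Let $Y$ be the relatively closed set of points of $W$ near which $\Psi$ is not flat. Then $\Psi(Y)\subset Z$. By (T1) and the preceding remark, it suffices to show that $\Psi(Y)$ has empty interior in $Z$.

Suppose that it contains a nonempty relatively open set $Z'$. Choose $p\in Z'$ with the largest possible number of preimages $y_1,\dots,y_l$ in $W$. Take disjoint small balls $U_i\Subset W$ centred at $y_i$. Then take a ball $B$ centred at $p$ which misses all the sets $\Psi(\p U_i)$ and satisfies $B\cap Z\subset Z'$. Let $W_i\subset U_i$ be the component of $\Psi^{-1}(B)$ containing $y_i$.

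The map $\Psi:W_i\to B$ is proper, and $\ww_{W_i}$ is stationary in $B$ with support $\Psi(W_i)$. By (V2), this varifold is a nonempty sum of some of the half-planes, with positive constant multiplicities. In particular $\Psi(W_i)\supset Z\cap B$ for every $i$. By the maximality of $l$, each point of $Z\cap B$ has exactly one preimage in each $W_i$. So $D_i:=W_i\cap\Psi^{-1}(Z)$ is closed in $W_i$ and homeomorphic to $\R^{n-1}$. In the exact sequence of cohomology with compact supports
\[
H_c^{n-1}(D_i;\mathbb Z_2)\longrightarrow H_c^n(W_i\setminus D_i;\mathbb Z_2)\longrightarrow H_c^n(W_i;\mathbb Z_2)
\]
the two outer groups are $\mathbb Z_2$. Hence $W_i\setminus D_i$ has at most two components. Each of them is mapped into a single half-plane, so at most two half-planes occur in $\ww_{W_i}$. By stationarity there are exactly two, and they are opposite. Thus no $y_i$ belongs to $Y$, which contradicts $p\in\Psi(Y)$.\hfill$\Box$

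\section{The Constancy of the Multiplicity and the Equation in the Domain}

\subsection{The separation lemma.}

A measurable set $A$ is called {\it trivial} in an open set if its characteristic function is $\mu$-a.e.\ constant there. Since $\mu$ has full support, a set which is trivial near each point of a connected open set is trivial in that open set.

\begin{Lm}\label{sep}
Let $O\subset\Sigma$ be open, let $E$ be relatively closed in $O$, and let $x_0\in E$ be a point of continuity of $\theta|_E$. Let $\tau<\theta(x_0)$. Then there is a ball $B$ centred at $x_0$ with the following property: every measurable set $A\subset\{N<\tau\}$ which is trivial near each point of $O\setminus E$ is trivial in $B$.
\end{Lm}

Such a point $x_0$ exists whenever $E\ne\emptyset$. This follows from Baire's theorem, since $\theta$ is upper semicontinuous and $E$ is locally compact.

\medskip

\noindent{\bf Proof of lemma~\ref{sep}.} Suppose that for each large $k$ there is such a set $A_k$ which is not trivial in $B_{1/k}(x_0)$. This ball contains a point where $A_k$ has $\mu$-density $1$ and a point where it has $\mu$-density $0$. Fix $r_k<1/k$ small enough, and move a ball of radius $r_k$ along the segment joining them. As $\mu$ is absolutely continuous and has full support, the intermediate value theorem gives $z_k\in B_{1/k}(x_0)$ with
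\begin{equation}\label{half}
\mu\big(A_k\cap B_{r_k}(z_k)\big)=\tfrac12\,\mu\big(B_{r_k}(z_k)\big).
\end{equation}
Let $\Psi$ be a blow-up along $(z_k,r_k)$. Let $E_\infty$ be the closed set of all subsequential limits of sequences $y_k\in(E-z_k)/r_k$. By lemma~\ref{blow}(c) and the continuity of $\theta|_E$ at $x_0$,
\begin{equation}\label{top}
\theta_\infty\ge\theta(x_0)\quad\text{on }E_\infty .
\end{equation}

We claim that $E_\infty$ is not contained in any closed set $Y$ with $\dim Y\le n-2$ and $\mu_\infty(Y)=0$. Suppose that it is, and let $Y_\delta$ be the closed $\delta$-neighbourhood of $Y$. By (T1), $\overline B_1\setminus Y_\delta$ lies in a connected open set $W\Subset\R^n\setminus Y$. For large $k$ the set $z_k+r_kW$ is contained in $O\setminus E$, so $A_k$ is trivial in it. By (\ref{half}),
\[
\tfrac12\,\mu_k(B_1)\le\mu_k(\overline B_1\cap Y_\delta).
\]
Letting $k\to\infty$ and then $\delta\to0$, we get $\mu_\infty(B_1)=0$, contrary to lemma~\ref{blow}(c). This proves the claim.

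By (\ref{top}) and lemma~\ref{blow}(b), $\Psi(E_\infty)$ is contained in $Z:=\{\Theta(\ww,\cdot)=\theta(x_0)\}$. The claim shows that $Z\ne\emptyset$, so (V3) applies. If $\dim Z\le n-2$, then $Y=\Psi^{-1}(Z)$ contradicts the claim, by (T1) and because $\|\ww\|(Z)=0$. Thus $Z$ contains an $(n-1)$-plane. By (V3), the support of $\ww$ is a union of half-planes bounded by that plane. There are finitely many of them, since the density is at least $1$ and the mass is locally finite. By lemma~\ref{book}, $\Psi$ is flat.

We now apply lemma~\ref{flat}. By the claim, $E_\infty\not\subset\Br\Psi$. Hence (\ref{top}) gives $c\ge\theta(x_0)>\tau$. From (\ref{half}) and (\ref{strong}) we obtain
\[
\tfrac12\,\mu_k(B_1)\le\mu_k\big(B_1\cap\{N_k<\tau\}\big)\longrightarrow0,
\]
which again contradicts $\mu_\infty(B_1)>0$.\hfill$\Box$

\subsection{The integration by parts formula.}

\begin{Lm}\label{ibp}
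Identity (\ref{EL}) holds.
\end{Lm}

\noindent{\bf Proof of lemma~\ref{ibp}.} We may assume that $\spt\varphi$ is contained in a ball $\Omega'\Subset\Omega$. We shall approximate $\varphi$ by functions which are locally functions of $\Phi$.

For small $t>0$ and $y\in\Omega'$, let $r(y)$ be the least radius with $L(y,r(y))=t$. Since $L$ is continuous and positive, $r(y)\to0$ uniformly as $t\to0$. Take a partition of unity $\chi_j\in C^\infty_c(B^m_t(p_j))$ of $\R^m$, where the balls have overlap bounded in terms of $m$ and $|\nabla\chi_j|\le C/t$. Let $U_{ji}$ be the components of $\Omega\cap\Phi^{-1}(B_t^m(p_j))$. By (\ref{round}),
\begin{equation}\label{comp}
y\in U_{ji}\cap\Omega'\quad\Longrightarrow\quad U_{ji}\subset B_{\kappa r(y)}(y).
\end{equation}
The functions $\psi_{ji}:=\mathbf 1_{U_{ji}}\,\chi_j(\Phi)$ form a locally finite partition of unity of $\Omega$, of class $W^{1,n}_{loc}$. Choose $x_{ji}\in U_{ji}$ and put
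\[
\varphi_t:=\sum_{j,i}\varphi(x_{ji})\,\psi_{ji}.
\]
For small $t$, (\ref{comp}) shows that the sets $U_{ji}$ with $\varphi(x_{ji})\ne0$ lie in a compact subset of $\Omega'$, so the sum is finite. For these sets $\Phi(\p U_{ji})\subset\p B^m_t(p_j)$. Applying (\ref{stat}) on $U_{ji}$ to the products of $\chi_j$ with constant vectors, we see that $\varphi_t$ satisfies (\ref{EL}).

Since $\sum\psi_{ji}=1$ and $\sum d\psi_{ji}=0$, inclusion (\ref{comp}) gives in $\Omega'$
\[
|\varphi_t-\varphi|(y)\le C\,r(y),\qquad|d\varphi_t|(y)\le C\,t^{-1}r(y)\,|d\Phi|(y).
\]
Moreover $\omega_nr(y)^n\le\mathcal L^n\{z\in\Omega:|\Phi(z)-\Phi(y)|\le t\}$. By Fubini's theorem and (\ref{en}),
\[
\int_{\Omega'}|d\varphi_t|^n\le\frac{C}{t^n}\int_\Omega dz\int_{\{y\in\Omega\,:\,|\Phi(y)-\Phi(z)|\le t\}}|d\Phi|^n(y)\,dy\le C\,C_0\,\mathcal L^n(\Omega).
\]
So $\varphi_t\to\varphi$ uniformly and weakly in $W^{1,n}$. The expression $NJ\,\nabla^\Phi\varphi_t$ is linear in $d\varphi_t$, with coefficients bounded by $N|d\Phi|^{n-1}\in L^{n/(n-1)}$. We can therefore pass to the limit in (\ref{EL}).\hfill$\Box$

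\subsection{Proof of theorem~\ref{th1}.}

Assertion (iv) is lemma~\ref{ibp}, and the first two statements of (i) are contained in lemma~\ref{disc}.

\medskip

\noindent{\it The multiplicity is constant.} Let $E$ be the closed set of points near which $N$ is not $\mu$-a.e.\ constant. Suppose that $E\neq\emptyset$. Choose a point of continuity $x_0$ of $\theta|_E$, and a number $\tau$ with
\[
\tau<\theta(x_0)<(1+\ep_0)\tau.
\]
By lemma~\ref{sep} there is a ball $B$ around $x_0$ in which all the sets $\{N<s\}$, $s\le\tau$, are trivial. If $\{N<\tau\}$ has full $\mu$-measure in $B$, it follows that $N$ is $\mu$-a.e.\ constant in $B$. Otherwise $N\ge\tau$ holds $\mu$-a.e.\ in $B$, and lemma~\ref{allard} applies at $x_0$. In both cases $x_0\notin E$, a contradiction.

Thus $N$ is $\mu$-a.e.\ constant on $\Sigma$, and from now on we normalize $N\equiv1$. At a regular point the area formula gives $\theta=1$. Together with lemma~\ref{allard}, this shows that
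\begin{equation}\label{gap}
\cG=\{\theta=1\},\qquad\cB=\{\theta\ge1+\ep_0\}.
\end{equation}
Since $\mu_\infty(B_1)>0$ and $\theta_\infty\ge1$, formula (\ref{strong}) also shows that
\begin{equation}\label{one}
c=1\quad\text{for every flat blow-up.}
\end{equation}

\noindent{\it The singular set is porous.} We claim that for each compact $Q\subset\Omega$ there is $\eta>0$ such that every ball $B_r(z)$, with $z\in Q$ and $r<\eta$, contains a ball of radius $\eta r$ disjoint from $\cB$. Otherwise we find $z_k\to x_0$ and $r_k\to0$ such that $(\cB-z_k)/r_k$ meets every ball of radius $1/k$ contained in $B_1$. Let $\Psi$ be a corresponding blow-up. Choose $y\in B_1$ at which $\Psi$ is differentiable with $d\Psi(y)\ne0$, and put
\[
s_k:=\Big(\frac1k+\sup_{B_2}|\Phi_k-\Psi|\Big)^{1/2}.
\]
The rescalings of $\Phi$ with centres $z_k+r_ky$ and radii $r_ks_k$ converge to the linear map $d\Psi(y)/|d\Psi(y)|$, which is a flat blow-up. Along this new sequence every point of $\R^n$ is a limit of rescaled singular points. By (\ref{gap}) and lemma~\ref{blow}(c), its constant $c$ is at least $1+\ep_0$. This contradicts (\ref{one}) and proves the claim.

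A porous set has Hausdorff dimension less than $n$. In particular $\cB$ is null and nowhere dense. Inequality (\ref{osc}) holds for $\Phi$ as well, and with (\ref{doub}) it gives $L(x,5r)^n\le C\int_{B_r(x)}|d\Phi|^n$ for small $r$. By Vitali's covering lemma, $\Phi$ maps null sets to $\mathcal H^n$-null sets. So $\mathcal H^n(\Phi(\cB))=0$.

Near a regular point, $\Phi$ is a quasiconformal homeomorphism onto a smooth manifold. Hence $J>0$ almost everywhere, by (T3). The measure $\mu$ therefore has the same null sets as $dvol_h$. This completes (i) and (ii).

\medskip

\noindent{\it The singular set does not separate.} Let $O$ be open and connected. Suppose that $O\setminus\cB$ is the union of two disjoint nonempty open sets $A$ and $A'$. Since $\cB$ is nowhere dense, $E:=O\cap\overline A\cap\overline{A'}$ is a nonempty subset of $\cB$. Since $\mu(\cB)=0$, the set $A$ is trivial near each point of $O\setminus E$. Let $x_0$ be a point of continuity of $\theta|_E$. By (\ref{gap}) we can choose $\tau\in(1,\theta(x_0))$, and then $\{N<\tau\}=\Sigma$. Lemma~\ref{sep} says that $A$ is trivial near $x_0$. This is impossible, since every neighbourhood of $x_0$ meets both open sets $A$ and $A'$. Theorem~\ref{th1} is proved.\hfill$\Box$

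\subsection{Proof of theorem~\ref{th2} and of the corollaries.}

\noindent{\bf Proof of theorem~\ref{th2}.} Let $\mathbf c$ be a tangent cone at $x$, obtained along scales $t_k\to0$. It is integral, by Allard's compactness theorem. Choose $r_k$ with $L(x,r_k)=t_k$, and take a blow-up $\Psi$ with $z_k=x$. Then $\ww\le\mathbf c$. Since $\theta_\infty(0)\ge\theta(x)$, property (V1) gives
\[
\|\ww\|(B^m_t(0))\ge\theta(x)\,\omega_nt^n=\|\mathbf c\|(B_t^m(0))\qquad\forall t>0.
\]
Thus $\ww=\mathbf c$ and $\theta_\infty(0)=\theta(x)$.

Suppose that $\mathbf c$ is invariant under translations along a subspace $Z$ of dimension $n-2$. It is then the product of $Z$ with the cone over a stationary integral $1$-varifold in a sphere. Such a varifold is a finite geodesic network \cite{AA}. So, near each point outside $Z$, the support of $\mathbf c$ lies in finitely many half-planes with a common boundary. By lemma~\ref{book}, $\Psi$ is flat near each point of $\R^n\setminus\Psi^{-1}(Z)$. This set is connected and dense by (T1). Hence $\Psi$ is flat, and $\mathbf c$ is a multiple of a plane.

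It follows that at a point of $\cB\setminus\cB'$ no tangent cone is invariant along $n-2$ directions. For a varifold with bounded mean curvature, the points of the support with this property form a set of Hausdorff dimension at most $n-3$ (Almgren's stratification, see \cite{Wh}). Applying this to $\vv_U$, with $U$ in a countable basis of coordinate balls, proves the first assertion.

Now let $x\in\cB'$, and let $\mathbf c$ be a plane with multiplicity $q=\theta(x)$. By lemma~\ref{flat}, $\Psi$ is quasiregular. For a small ball $U$ centred at $0$, the varifold $\ww_U$ has constant density $q$ near $0$. By (\ref{sum}) and (\ref{one}), each point of the plane close to $0$ and outside $\Psi(\Br\Psi)$ has exactly $q$ preimages in $U$. So $q$ is an integer, and by (T2) the local degree of $\Psi$ at $0$ is $\pm q$. Finally $q>1$ by (\ref{gap}).\hfill$\Box$

\medskip

\noindent{\bf Proof of corollary~\ref{co1}.} The varifold $\vv$ is rectifiable by (V2). Let $\Phi$ be a bi-Lipschitz chart of its support $S$, defined on a ball, and let $N:=\Theta(\vv,\Phi(\cdot))$. By (V1), $N\ge1$ is locally bounded, and (\ref{growth}) holds. For a relatively compact open set $U$, the varifold $\vv_U$ is the restriction of $\vv$ to $\Phi(U)$. This set is open and closed in $S\setminus\Phi(\p U)$, so (\ref{stat}) holds. By theorem~\ref{th1} the density is a.e.\ constant in each chart, hence on $S$. All blow-ups of $\Phi$ are bi-Lipschitz, so their local degree is $\pm1$. Therefore $\cB'=\emptyset$, and theorem~\ref{th2} gives the dimension bound.\hfill$\Box$

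\medskip

\noindent{\bf Proof of corollary~\ref{co2}.} By theorem~\ref{th1}, $N$ is constant. With $\lambda=|d\Phi|$ we have $J=\lambda^n$ and $\nabla^\Phi\varphi=\lambda^{-2}d\Phi(\nabla_h\varphi)$. So (\ref{EL}) is the weak form of the $n$-harmonic map equation
\[
\dv_h\big(\lambda^{n-2}\nabla_h\Phi\big)=\lambda^{n-2}\,\mathrm{tr}_h\,\mathbb I(\Phi)(d\Phi,d\Phi).
\]
H\"older continuous weak solutions of this system are locally $C^{1,\alpha}$ (see \cite[Section 3]{HL} and \cite{MY}). They are smooth where $d\Phi\ne0$, since the system is nondegenerate there. Finally, by \cite{Il}, a nonconstant $C^1$ weakly conformal $n$-harmonic map on a connected Riemannian manifold of dimension $n\ge3$ has a discrete critical set.\hfill$\Box$

\appendix
\section{Appendix}

\begin{Prop}\label{propA}
Let $\Phi\in W^{1,n}_{loc}(\Sigma,M)$ be nonconstant and of bounded distortion, and let $N$ be a multiplicity. Then $(\Phi,N)$ is target stationary if and only if (\ref{EL}) holds.
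\end{Prop}

\noindent{\bf Proof of proposition~\ref{propA}.} One implication is lemma~\ref{ibp}. Assume (\ref{EL}). By approximation it holds for all compactly supported $\varphi\in W^{1,n}\cap L^\infty$. Applying it to the components of $\mathbf 1_UF(\Phi)$ gives (\ref{stat}). In particular lemma~\ref{cont} is available. It remains to prove (\ref{growth}).

Fix $x$ and let $p=\Phi(x)$. For small $\ep>0$ put
\[
s(q):=\max\{|q-p|,\ep\},\qquad\ell:=\log(1/s),\qquad F(q):=s^{-n}\ell^{1-n}(q-p).
\]
We work in a coordinate ball centred at $x$, so small that $\ell\ge1$ and $\Lambda s\ell\le1$ on its image. A direct computation gives there
\[
\dv_TF\ge(n-1)(s\ell)^{-n},\qquad|F|\le(s\ell)^{1-n},\qquad|H\cdot F|\le(s\ell)^{-n}.
\]
Let $\varphi\ge0$ be a cut-off function. Testing (\ref{EL}) with the components of $\varphi^nF(\Phi)$, we obtain
\[
(n-2)\int\varphi^n\,(s\ell)^{-n}(\Phi)\,d\mu\le n\int\varphi^{n-1}|\nabla^\Phi\varphi|\,(s\ell)^{1-n}(\Phi)\,d\mu .
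\]
By (\ref{dist}), $|\nabla^\Phi\varphi|^nJ\le C|d\varphi|^n$. H\"older's inequality then gives
\[
\int\varphi^n\,|d\log\ell(\Phi)|^n\le C\int|d\varphi|^n,
\]
with $C$ independent of $\ep$. Let $\ep\to0$. By (\ref{sob}) and Fatou's lemma, for almost every small $\rho$ the map $\Phi$ either omits $p$ on $\p B_\rho(x)$ or is identically $p$ on this sphere. In the second case it is constant in $B_\rho(x)$, by (\ref{maxp}).

So, unless $\Phi$ is constant near $x$, it omits $\Phi(x)$ on arbitrarily small spheres centred at $x$. As in the proof of lemma~\ref{disc}, this implies that $\Phi$ is constant on no open set. Each $x$ thus lies in a ball $U$ with $d:=\dist(\Phi(x),\Phi(\p U))>0$. Let $U':=U\cap\Phi^{-1}(B^m_{d/4}(\Phi(x)))$. If $t<d/4$ and $B_t^m(q)$ meets $\Phi(U')$, then $B^m_{d/2}(q)$ misses $\Phi(\p U)$, and (V1) gives
\[
\mu\big(U'\cap\Phi^{-1}(B^m_t(q))\big)\le e^{\Lambda d/2}\,(2t/d)^n\,\mu(U).
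\]
For $t\ge d/4$ the left-hand side is at most $(4t/d)^n\mu(U)$. A finite covering gives (\ref{growth}).\hfill$\Box$

\end{document}
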